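\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem*{maintheorem}{Theorem}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ad}{Ad}
\newcommand{\A}{\mathcal A}
\newcommand{\g}{\mathfrak g}
\newcommand{\z}{\mathfrak z}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\eps}{\varepsilon}

\title{Local rigidity of mapping class group actions on moduli spaces of flat connections}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
Let $\Gamma$ be the mapping class group of a surface $\Sigma$ of genus $g$ with one boundary component. We prove that the action of $\Gamma$ on $\Hom(\pi_1(\Sigma),G)$ is smoothly locally rigid when $G$ is a compact, simply connected Lie group and $g\geq 9$. We prove the same for the action on the moduli space of stable bundles of rank $n$ and coprime degree when $g\geq 2n^2+4$.
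\end{abstract}

\section{Introduction}

Compact Lie groups give rise to smooth actions of mapping class groups on closed manifolds, and we begin by describing the two families studied here. Let $\Sigma$ be a compact oriented surface of genus $g$ with one boundary component, $\pi$ its fundamental group based on the boundary, and $\Gamma$ its mapping class group. Let $G$ be a compact, connected, simply connected Lie group. Standard generators $a_1,b_1,\dots,a_g,b_g$ of $\pi$ identify
\[
 R=\Hom(\pi,G)\cong G^{2g}.
\]
We use the same letter for an element of $\pi$ and for its holonomy. The group $\Gamma$ acts on $R$ and preserves the boundary holonomy $\mu=\prod_i[a_i,b_i]$.

For the second family, let $G=\SU(n)$, $n\geq2$, and let $\zeta$ generate the centre. Then
\[
 R_\zeta=\mu^{-1}(\zeta)\qquad\text{and}\qquad M=R_\zeta/G
\]
are closed manifolds. The space $M$ is the moduli space of stable bundles of rank $n$ with a fixed determinant of coprime degree on the closed surface of genus $g$ \cite{NS}. It carries a $\Gamma$-invariant symplectic form \cite{AB}.

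A smooth action of a finitely generated group on a closed manifold is \emph{locally rigid} if, for some $r$, every smooth action which is sufficiently $C^r$-close to it on a finite generating set is conjugate to it by a smooth diffeomorphism $C^1$-close to the identity. The perturbation need not preserve any structure. Whether mapping class groups act locally rigidly on such moduli spaces is among the questions in Fisher's survey \cite{Fis}.

Goldman \cite{Go97} and Pickrell and Xia \cite{PX} proved ergodicity of the actions on moduli spaces. Andersen and Villemoes computed the first cohomology with coefficients in smooth functions for $G=\mathrm U(1)$ \cite{AV}, and in regular functions for $\mathrm{SL}_2(\mathbb C)$ \cite{AV2}. We know of no earlier local rigidity theorem for a non-abelian $G$. We answer the question for both families in large genus (Theorems~\ref{thm:R} and~\ref{thm:M}).

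\begin{maintheorem}
For $g\geq9$ and every compact, connected, simply connected $G$, the action of $\Gamma$ on $R$ is locally rigid.
\end{maintheorem}

\begin{maintheorem}
For $G=\SU(n)$ and $g\geq 2n^2+4$, the action of $\Gamma$ on $M$ is locally rigid.
\end{maintheorem}

The second theorem passes at once to any quotient of $\Gamma$ through which the action factors. We do not claim that the genus bounds are sharp, and we do not treat singular moduli spaces.

Two steps of the proof have analogues in \cite{AV}. There, the value of a cocycle on a Dehn twist is projected to the vectors fixed by the twist. The result depends naturally on the curve, and relations in $\Gamma$ then force it to vanish. Regularity is obtained afterwards by a telescoping sum along the orbits of a twist. We use a telescoping sum to find invariants, and a similar naturality argument with conditional expectations in place of orthogonal projections, and with relations between arcs in place of the chain and lantern relations.

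Section~\ref{sec:mot} explains which cohomology group has to be computed, and Section~\ref{sec:coh} shows that its vanishing implies local rigidity. Section~\ref{sec:arcs} collects the topology we need. In Section~\ref{sec:fun} we find the functions and $1$-forms invariant under the mapping class group of a subsurface. The main theorems are proved in Section~\ref{sec:comp}.

\section{Motivation}\label{sec:mot}

Local rigidity is known for isometric actions of groups with property~(T), and for affine actions of higher rank lattices, by work of Fisher and Margulis \cite{FM1,FM2}. Neither theorem applies here. The derivative of a power of a Dehn twist grows linearly, so there is no invariant Riemannian metric. Thus property~(T), which Yang has announced for closed surfaces of genus at least five (see \cite{CFS}), does not settle the question. We make no use of it.

An infinitesimal deformation of an action is a cocycle with values in vector fields. An actual perturbation only gives an approximate cocycle. To run a Newton iteration, as Moser \cite{Mos} and Damjanovi\'c and Katok \cite{DK} do for abelian groups, one must correct approximate cocycles with a polynomial loss in the frequency. We build this requirement into the coefficient module, in the spirit of Colombeau's algebras \cite{Col}. What remains is an exact cohomology computation.

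\section{Group cohomology}\label{sec:coh}

A cocycle $c$ with values in a module defines an affine action $\gamma\cdot u=\gamma u+c(\gamma)$. It is a coboundary exactly when this action has a fixed point. The cocycle identity gives
\begin{equation}\label{eq:conj}
 c(\gamma\tau\gamma^{-1})=\gamma c(\tau)+(1-\gamma\tau\gamma^{-1})c(\gamma).
\end{equation}
For commuting elements this reads
\begin{equation}\label{eq:comm}
 (\gamma-1)c(\tau)=(\tau-1)c(\gamma).
\end{equation}

\subsection{Band-limited sequences}

Fix integers $N_k\to\infty$. We write $N$ for $N_k$ and suppress $k$; all statements hold for every such sequence. A sequence of numbers is \emph{moderate} if it is $O(N^C)$ for some $C$, and \emph{negligible} if it is $O(N^{-C})$ for every $C$. A sequence of smooth functions is negligible if each of its $C^r$ norms $\|\cdot\|_r$ is.

Embed a closed manifold $Q$ in $(-1,1)^m$. A sequence of functions on $Q$ is \emph{band-limited} if, up to a negligible sequence, it is the restriction of $2\pi$-periodic trigonometric polynomials of degree $O(N)$ and moderate supremum norm. Let $\A(Q)$ be the space of band-limited sequences modulo negligible ones. Embedding a vector bundle in a trivial one, we define $\A(Q,TQ)$ and $\A(Q,T^*Q)$ likewise.

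Suppose $Q$ is connected and real analytic. A sequence is \emph{generically negligible} if there is an analytic function $\Theta\neq0$ such that, for every $C$, its supremum on $\{|\Theta|\geq N^{-C}\}$ is negligible.

\begin{lemma}\label{lem:A}
\begin{enumerate}
\item[(a)] The space $\A(Q)$ does not depend on the embedding. Band-limited sequences are preserved by pull-back under smooth maps, by differential operators with smooth coefficients, and by integration over a factor of a product against a finite measure.
\item[(b)] Let $\mathcal P_N$ denote the polynomials of degree at most $N$ in the matrix entries on $G^m$. A sequence in $\mathcal P_{CN}$ with moderate $L^2$ norm is band-limited. Conversely, a band-limited sequence on $G^m\times Q$ lies, up to a negligible one, in some $\mathcal P_{C'N}$ as a function of the first variable.
\item[(c)] A generically negligible element of $\A(Q)$ is zero.
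\end{enumerate}
In (a) and (b) the degree bound of the result depends only on that of the input.
\end{lemma}

\begin{proof}
(a) The number of frequencies involved is moderate, so it suffices to consider one exponential. Let $\chi$ and $F$ be smooth and periodic, and $|\xi|\leq CN$. Integration by parts shows that the Fourier coefficient of $\chi e^{i\xi\cdot F}$ at $\eta$ is $O(|\eta|^{-l})$ for all $l$, uniformly for $|\eta|\geq C'N$. This handles pull-backs and smooth factors. Derivatives and integrals are immediate.

(b) On $\mathcal P_N$ the supremum and $L^2$ norms agree up to a moderate factor. In local coordinates $h\exp(t_1\xi_1)\cdots\exp(t_d\xi_d)$, where the $\xi_i$ generate circles, an element of $\mathcal P_N$ is a trigonometric polynomial of degree $O(N)$. Now use (a) and a partition of unity. For the converse, replace each exponential by its Taylor polynomial of degree $C'N$.

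(c) The function $\Theta$ vanishes to bounded order, so every ball of radius $\delta$ contains a point where $|\Theta|\geq c\delta^{m}$. Take $\delta=N^{-l}$ with $l$ arbitrary. Since all derivatives are moderate, the supremum norm is negligible, and by interpolation so is every $C^r$ norm.
\end{proof}

As $\A(Q)$ is a module over $C^\infty(Q)$, it is the space of sections of a sheaf. We may therefore speak of elements defined, or vanishing, on an open set.

\subsection{A criterion for local rigidity}

\begin{proposition}\label{prop:KAM}
Let a finitely presented group $\Gamma$ act smoothly on a closed manifold $Q$. If $H^1(\Gamma,\A(Q,TQ))=0$ for every sequence $(N_k)$, then the action is locally rigid.
\end{proposition}

\begin{proof}
A finite presentation gives operators $d^0$ and $d^1$, where $d^0v=(v-sv)_s$, and $d^1$ evaluates a tuple $u=(u_s)$ of vector fields, indexed by the generators, on the relators. Extension to the torus, a smooth Fourier cutoff at degree $N$, and projection to $TQ$ define operators $S_N$ with $\|u-S_Nu\|_0\leq C_rN^{-r}\|u\|_r$.

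We claim that there is an integer $\sigma\geq2$ with the following property. If
\[
 N\geq\sigma,\qquad \|u\|_0\leq1,\qquad \|u-S_Nu\|_0\leq N^{-\sigma},\qquad \|d^1u\|_0\leq N^{-\sigma},
\]
then $\|u-d^0v\|_0\leq N^{-2}$ for some $v$ given by a trigonometric polynomial of degree at most $\sigma N$ and size at most $N^\sigma$. Otherwise, choose a counterexample $(N_k,u_k)$ for $\sigma=k$. Then $(S_{N_k}u_k)$ is a cocycle in $\A(Q,TQ)$, hence a coboundary, which is a contradiction for large $k$. By Bernstein's inequality, the field $v$ in the claim satisfies $\|v\|_r\leq C_rN^{\sigma+r}$ for all $r$.

Write a perturbed generator as $\exp(u_s)\circ s$, and let $u'$ describe the conjugate of the perturbed action by $\exp(v)$. While $\|u\|_1$ and $\|v\|_1$ are small, the usual estimates for composition and inversion \cite{Ham} give
\begin{gather*}
 \|d^1u\|_0\leq C\|u\|_0\|u\|_1,\qquad \|u'\|_r\leq C_r(1+\|u\|_r+\|v\|_r),\\
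 \|u'-u+d^0v\|_0\leq C(\|u\|_0+\|v\|_0)(\|u\|_1+\|v\|_1).
\end{gather*}
We construct tuples $u_j$ with $\|u_j\|_0\leq\eps_j$, starting from $\eps_0=\|u_0\|_0$. Let $n_j$ be the least integer $N\geq\sigma+j$ with $\|u_j-S_Nu_j\|_0\leq N^{-\sigma}\eps_j$. Apply the claim to $u_j/\eps_j$, multiply the resulting field by $\eps_j$ to get $v_j$, and conjugate to get $u_{j+1}$. Put $\eps_{j+1}=\eps_j/n_j$ and $A_{j,r}=1+\|u_j\|_r$.

Suppose the steps before the $j$th are valid. Minimality of $n_j$ and $\eps_j\leq2^{-j}$ give $n_j^{r-\sigma}\eps_j\leq C_rA_{j,r}$ for $r>\sigma$, and the same holds at the earlier steps. Hence $A_{i+1,r}\leq C_rn_i^{2\sigma}A_{i,r}$ for $i<j$. Since $n_i\geq i+2$ and $\prod_{i<j}n_i=\eps_0/\eps_j$, we obtain
\begin{equation}\label{eq:KAM}
 A_{j,r}\leq C_rA_{0,r}\,\eps_j^{-2\sigma-1},\qquad n_j^{r-\sigma}\leq C_rA_{0,r}\,\eps_j^{-2\sigma-2}.
\end{equation}
Fix $r_0$ with $r_0-\sigma\geq4(2\sigma+2)(\sigma+2)$, and assume $A_{0,r_0}\leq2$. Then $n_j^{\sigma+2}\leq C\eps_j^{-1/4}$, and $\|u_j\|_1\leq C\eps_j^{3/4}$ by interpolation. If $\eps_0$ is small, it follows that $\|d^1u_j\|_0\leq n_j^{-\sigma}\eps_j$, so the claim applies. Moreover $\|v_j\|_1\leq C\eps_j^{3/4}$ and
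\[
 \|u_{j+1}\|_0\leq n_j^{-2}\eps_j+Cn_j^\sigma\eps_j^{7/4}\leq\eps_{j+1}.
\]
This closes the induction. Letting $r$ grow in \eqref{eq:KAM} shows that $n_j=O(\eps_j^{-\theta})$ for every $\theta>0$. So $\sum_j\|v_j\|_r<\infty$ for all $r$, and the composed conjugacies converge to a smooth conjugacy, at $C^1$ distance $O(\eps_0^{3/4})$ from the identity.
\end{proof}

\section{Twists and arcs}\label{sec:arcs}

Fix an interval $I\subset\partial\Sigma$ starting at the base point. An \emph{arc} is a properly embedded arc with both ends in the interior of $I$, up to isotopy among such arcs. An oriented arc defines an element of $\pi$. A \emph{system} $X$ is a set of disjoint arcs with connected complement, and $\Gamma_X$ is its pointwise stabiliser. Two arcs of a system are \emph{linked}, \emph{nested} or \emph{side by side} if their ends occur in the order $xyxy$, $xyyx$ or $xxyy$, respectively.

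The generators $a_i,b_i$ are represented by a linked pair, the $i$th \emph{handle}, with holonomy $y_i=(a_i,b_i)$. A \emph{block} $S$ is a subsurface formed by consecutive handles. Its mapping class group $\Gamma(S)$ changes only the coordinates $y_S$ of the block, and preserves the product $\mu_S$ of their commutators. The following facts are standard; see \cite[\S\S1.3, 4.4, 5.1, 5.3]{FaM}.

\begin{lemma}\label{lem:top}
\begin{enumerate}
\item[(a)] Systems whose ends occur in the same order are related by an element of $\Gamma$.
\item[(b)] The complement of $X$ has genus at least $g-|X|$. If its genus is positive, $X$ can be enlarged by an arc with prescribed ends. Every system lies in a \emph{full} system, with $2g$ arcs. The arcs of a full system form a free basis of $\pi$, and so do the dual loops.
\item[(c)] The group $\Gamma$ is finitely presented, and is generated by the groups $\Gamma(S)$ for blocks of two handles. It is perfect for $g\geq3$.
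\item[(d)] Let $g\geq3$ and let $a,x$ be linked. Then $\Gamma_a$ is generated by $\Gamma_{a,x}$ and the twist on a curve $e$ which misses $a$, meets $x$ once, and for which $\Sigma\setminus(a\cup x\cup e)$ is connected.
\end{enumerate}
\end{lemma}

Suppose that, in a system, the end of $x$ immediately precedes the start of $y$. Then $xy$ is an arc, and $x,y,xy$ cut off a disc, which we call a \emph{triangle}. Its \emph{corners} are the places $p_0,p_1,p_2$ on $I$ where $x$ starts, where $x$ meets $y$, and where $y$ ends. If they are cyclically increasing, two sides lie side by side and the third encloses them. If they are cyclically decreasing, the sides are pairwise linked. A \emph{slide} replaces one of two sides of a triangle, both belonging to a full system, by the third side.

\begin{lemma}[Bene \cite{Bene}]\label{lem:slide}
Any two full systems are related by a sequence of slides.
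\end{lemma}

\subsection{Averaging along an arc}

For a non-separating arc $x$, let $E_x$ be the conditional expectation, for Haar measure on $R$, onto the functions of $\rho|_{\pi_1(\Sigma\setminus x)}$. In the basis dual to a full system containing $x$, it integrates out one coordinate. So it acts on $\A(R)$.

\begin{lemma}\label{lem:E}
\begin{enumerate}
\item[(a)] We have $\gamma E_x\gamma^{-1}=E_{\gamma x}$. The operators of a system commute, and the product over a full system is integration over $R$. If $x,y,w$ are the sides of a triangle, then $E_xE_y=E_xE_w=E_yE_w$.
\item[(b)] Orient $x$ from its first end to its second. Consider a conjugation invariant function of the holonomies of a system containing $x$. Then $E_x$ averages it over $h\in G$ under the substitution which fixes $x$ and replaces every other arc $y$, running from $s$ to $t$, by $k(s)\,y\,k(t)^{-1}$. Here $k=h$ before the ends of $x$, $k=1$ between them, and $k=x^{-1}hx$ after them.
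\end{enumerate}
\end{lemma}

\begin{proof}
Part (a) is read off in a dual basis, noting that the three pairs of sides of a triangle have complements with the same fundamental group. For (b), regard $\rho$ as a flat bundle trivialised along $I$. The fibre over which $E_x$ integrates is obtained by cutting along $x$ and regluing with a parallel automorphism, equal to $h$ at one end of $x$ and to $x^{-1}hx$ at the other. Keep the trivialisation between the ends and continue it along $I$. This gives the stated substitution, up to an overall conjugation.
\end{proof}

\section{Functions on the moduli spaces}\label{sec:fun}

Let $P$ be a compact connected Lie group, regarded as a space of parameters $p$ on which $\Gamma$ acts trivially. In this section $Q$ is either $R\times P$ or $R_\zeta$. A system $X$ is \emph{admissible} if the cut surface $Y$ has genus at least $2$ and, when $Q=R_\zeta$, if $X$ is a non-empty union of handles. Let
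\[
 q=q_X\colon Q\to B
\]
record the holonomies of the arcs of $X$, together with $\mu$ and $p$ when $Q=R\times P$. A tuple in $G$ is \emph{irreducible} if its centraliser is finite. The irreducible tuples are the regular points of $\mu$.

\begin{lemma}\label{lem:fib}
For admissible $X$, the fibres of $q$ are connected, and $\ker dq=H^1(Y,\partial Y;\g_\rho)$. Near each point of $B$ there is a smooth section of $q$, along which a given handle of $Y$ is irreducible. In particular, $q^*$ is injective.
\end{lemma}

\begin{proof}
A fibre consists of the flat bundles on $Y$ which are trivialised along the pieces of $I$ and have prescribed holonomy along the other segments of $\partial Y$. This identifies $\ker dq$. If $Y$ has genus $h$ and $r$ boundary components, the fibre is
\[
 \{(y,w_2,\dots,w_r)\in G^{2h}\times G^{r-1}\mid \mu(y)\,w_2d_2w_2^{-1}\cdots w_rd_rw_r^{-1}=d_1\}
\]
for certain $d_i\in G$. Every element of $G$ is a commutator \cite{Goto}, and the fibres of $\mu$ are connected \cite[Theorem 7.2]{AMM}. So the fibre is connected. Prescribing one irreducible handle and solving for another gives a regular point in it.
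\end{proof}

\subsection{Twist fields}

Given a non-separating curve $\gamma$, choose standard generators in which its twist is $a_1\mapsto a_1b_1$. For a polynomial class function $f$ on $G$, the \emph{twist field} moves $a_1$ with velocity $a_1\nabla f(b_1)$ and fixes the other coordinates. These fields generate Goldman's flows \cite{Go86}. The vectors $\nabla f(b_1)$ lie in the centraliser $\z(b_1)\subset\g$, and span it when $b_1$ is regular. The next lemma is a version of the infinitesimal transitivity of Pickrell and Xia \cite{PX}.

\begin{lemma}\label{lem:span}
For admissible $X$, twist fields of curves in $Y$ span $\ker dq$ at some regular point of $q$.
\end{lemma}

\begin{proof}
We begin with a one-holed torus. Let $b$ topologically generate a maximal torus $T$, and let $a$ represent a Coxeter element. By \cite{Kos}, $a$ is regular and fixes no non-zero vector in $\mathfrak t$. Moreover $\z(a)\otimes\mathbb C$ has one basis vector for each Coxeter orbit of roots, with non-zero component in every root space of the orbit. Hence $(a,b)$ is irreducible, and the spaces $\Ad_t\z(a)$, $t\in T$, span $\mathfrak t^\perp$. Also, $\mathfrak t$, $\z(a)$ and $\Ad_t\z(a)$ are independent for generic $t$. So three generic elements of $G$ have independent centralisers in $\g$.

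The twist fields of the curve $b$ give the vectors $(a\xi,0)$ with $\xi\in\mathfrak t$. Those of the curve $ab^j$ give vectors with second component $b\eta$, for any $\eta\in\z(ab^j)$. The elements $t\in T$ for which $tat^{-1}$ has the form $ab^j$ are dense, so these $\eta$ span $\mathfrak t^\perp$. Thus the twist fields span a space of dimension $\dim G=\dim\ker d\mu$. The same then holds at a generic pair.

In general, $\pi_1(Y)$ has a basis $x_1,\dots,x_m$ such that, for each $j\geq3$, any two of $x_1,x_2,x_j$ span a one-holed torus. Indeed, $Y$ is a disc with pairwise linked bands, and possibly some further bands parallel to the last. Restriction $Q\to\Hom(\pi_1(Y),G)$ is onto, so we may take all $x_i$ generic.

By Poincar\'e duality and the case of the torus, it suffices to show that a class in $H^1(Y;\g_\rho)$ vanishing on these tori is zero. On the three tori, a representing cocycle is the coboundary of unique vectors $v_{12},v_{1j},v_{2j}$. Their cyclic differences lie in $\z(x_1)$, $\z(x_j)$, $\z(x_2)$ and add up to zero, so they vanish. The cocycle is therefore the coboundary of $v_{12}$.
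\end{proof}

The following telescoping argument resembles the last proof in \cite{AV}.

\begin{lemma}\label{lem:tel}
Let $\tau$ be the twist on a non-separating curve, $V$ one of its twist fields, and $\Theta\neq0$ a $\tau$-invariant analytic function on $Q$. Let $\alpha$ be a sequence of $1$-forms such that, on every set $\{|\Theta|\geq N^{-C}\}$, $\alpha$ is moderate and $\tau^*\alpha-\alpha$ is negligible. Then $\alpha(V)$ is generically negligible.
\end{lemma}

\begin{proof}
Use generators in which $\tau$ is $a_1\mapsto a_1b_1$. If $Q=R_\zeta$, multiply $\Theta$ by the squared Jacobian of the commutator map at $y_2$. Let $|\Theta(\rho)|\geq N^{-C}$ and $\xi=\nabla f(b_1)$.

At $\tau^{-j}\rho$, take the tangent vector $v$ which moves $b_1$ with velocity $b_1\xi$. If $Q=R_\zeta$, add a component along $y_2$ to keep $\mu$ fixed. The length of $v$ is moderate, uniformly in $j$. Since $\xi$ commutes with $b_1$, we have $d\tau^i(v)=iV+v_i$ with $|v_i|=|v|$. Now
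\[
 \alpha(jV+v_j)-\alpha(v)=\sum_{i=0}^{j-1}(\tau^*\alpha-\alpha)(iV+v_i).
\]
For $j=N^l$ the right-hand side is negligible. So $|\alpha(V)(\rho)|=O(N^{C'-l})$, where $C'$ does not depend on $l$.
\end{proof}

\subsection{Invariants}

\begin{proposition}\label{prop:inv}
For admissible $X$, we have
\[
 \A(Q)^{\Gamma_X}=q^*\A(B)\qquad\text{and}\qquad\A(Q,T^*Q)^{\Gamma_X}=q^*\A(B,T^*B).
\]
The same holds over any open subset of $B$.
\end{proposition}

\begin{proof}
Let $(\theta_j)$ be a left invariant coframe on the group $B$, let $\vol$ be its product, and put $J=|q^*\vol|^2$. The critical values of $q$ form a semialgebraic set of measure zero, so some polynomial $\Delta\neq0$ on $B$ vanishes on them. Call the sets $\{|\Delta\circ q|\geq N^{-C}\}$ \emph{good}. They are unions of fibres, and $1/J$ is moderate on each of them by the \L ojasiewicz inequality.

Let $\alpha$ be an invariant $1$-form. By Lemmas~\ref{lem:span} and~\ref{lem:tel}, $\alpha\wedge q^*\vol$ is generically negligible, hence zero by Lemma~\ref{lem:A}(c). Let $\sum A_j\,q^*\theta_j$ be the orthogonal projection of $\alpha$ to the span of the $q^*\theta_j$. Then $JA_j\in\A(Q)$. On good sets, $\alpha-\sum A_j\,q^*\theta_j$ is negligible together with its derivatives, and hence so is $A_j\circ\tau-A_j$ for $\tau\in\Gamma_X$. If $\alpha$ is an invariant function, take instead the single function $A_1=\alpha$.

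In both cases Lemma~\ref{lem:tel} applies to $dA_j$, and as before $J^2dA_j\wedge q^*\vol=0$ in $\A$. So the derivative of $A_j$ along the fibres is negligible on good sets. The fibres are connected and form a bounded semialgebraic family, so their intrinsic diameters are uniformly bounded \cite[Chapter 4]{YC}. Hence $A_j$ has negligible oscillation on the fibres in a good set.

Choose local sections $s_i$ of $q$ and a subordinate partition of unity $\chi_i$. We have shown that $\alpha-q^*\sum\chi_is_i^*\alpha$ is generically negligible, so it is zero. The local statement follows by multiplying with cutoff functions on $B$.
\end{proof}

We record two consequences for cocycles with values in $\A(R\times P)$.

\begin{lemma}\label{lem:patch}
Let $X_0\sqcup X_1\sqcup X_2\sqcup X_3$ be admissible, and suppose $\Gamma_{X_0}$ is generated by $\Gamma_{X_0\cup X_1}$ and $\Gamma_{X_0\cup X_2}$. A cocycle on $\Gamma_{X_0}$ is a coboundary if its restrictions to $\Gamma_{X_0\cup X_i}$, $i=1,2,3$, are.
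\end{lemma}

\begin{proof}
Let $u_i$ be fixed points of the three subgroups. By Proposition~\ref{prop:inv}, $u_i-u_j=f_{ij}(X_i,X_j)$, where we suppress the variables $X_0,\mu,p$. By injectivity of $q^*$, the identity $f_{12}=f_{13}-f_{23}$ holds with independent variables. Setting the holonomies of $X_3$ equal to $1$, we get $u_1-f_{13}(X_1,1)=u_2-f_{23}(X_2,1)$. This point is fixed by both generating subgroups.
\end{proof}

The second consequence is a form of the higher rank trick \cite{DK}.

\begin{lemma}\label{lem:kun}
Let $c$ be a cocycle on $\Gamma$, and $S$ a block of at most $g-2$ handles. Then $c|_{\Gamma(S)}$ is cohomologous to a cocycle whose values depend only on $(y_S,\mu,p)$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:top}(a) we may assume that the other handles form a block $Z$. For functions of $y_Z$, put
\[
 E\phi=\sum_i\chi_i(\mu_Z)\,\phi(s_i(\mu_Z)),\qquad D\phi=((t-1)\phi)_t .
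\]
Here the $s_i$ are local sections of $\mu_Z$, $\chi_i$ is a subordinate partition of unity, and $t$ runs over a finite generating set of $\Gamma(Z)$. Thus $E^2=E$ and $DE=0$. Choose $C$ such that $c(s)$ has degree at most $CN$ in $y_Z$ for all $s$ in a finite generating set of $\Gamma(S)$. By Lemma~\ref{lem:A}, the restriction of $1-E$ to $\mathcal P_{CN}$ differs negligibly from an operator $K\colon\mathcal P_{CN}\to\mathcal P_{C'N}$.

We claim that, for some $\sigma$ and some negligible $\eps$, the $L^2$ norms satisfy
\begin{equation}\label{eq:gap}
 \|K\phi\|\leq N^\sigma\|D\phi\|+\eps\|\phi\|\qquad(\phi\in\mathcal P_{CN}).
\end{equation}
If not, then for each $j$ there is an $m_j$ such that, for infinitely many $k$, some unit vector satisfies $\|K\phi\|\geq N^j\|D\phi\|+N^{-m_j}$. If $k=k_j$ is large enough, the unit vector $\psi_j=K\phi/\|K\phi\|\in\mathcal P_{C'N}$ has $\|D\psi_j\|,\|E\psi_j\|\leq2N^{-j}$. For the sequence $(N_{k_j})$ we get a non-zero invariant element killed by $E$. This contradicts Proposition~\ref{prop:inv}.

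By \eqref{eq:gap} there is an operator $L$ of moderate norm, with values in $\mathcal P_{C'N}$, such that $LD-K$ has negligible norm on $\mathcal P_{CN}$. Let $L$ act in the variable $y_Z$. It then preserves $\A$ and commutes with $\Gamma(S)$. For $\phi=L((c(t))_t)$, equation \eqref{eq:comm} gives
\[
 (s-1)\phi=LDc(s)=c(s)-Ec(s).
\]
Finally, $Ec(s)$ depends only on $(y_S,\mu_Z,p)$, or equivalently on $(y_S,\mu,p)$.
\end{proof}

\section{Cohomology computation}\label{sec:comp}

\subsection{Functions}

\begin{proposition}\label{prop:block}
Let $g\geq8$. Every cocycle $c\colon\Gamma\to\A(R\times P)$ restricts to a coboundary on a block of four handles.
\end{proposition}

\begin{proof}
Divide $\Sigma$ into consecutive blocks $W,S_0,Z$ of genus $1$, $4$ and $g-5$. By Lemma~\ref{lem:top}(a) it suffices to treat $S_0$. Let $S$ be the union of $W$ and $S_0$, and let $T$ be the first handle of $Z$. We regard $p'=(\mu,p)\in G\times P$ as a parameter and suppress it. Let $\A_S$ and $\A_0$ consist of the functions of $(y_S,p')$ and of $(y_{S_0},p')$. By Lemma~\ref{lem:kun} we may assume that $c(\Gamma(S))\subset\A_S$.

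Define a retraction $E\colon\A(R\times P)\to\A_S$ as follows. Express the handles after $T$ in terms of $y_S,y_T,\mu$ by means of local sections and a partition of unity, and then integrate over $y_T$. This retraction commutes with $\Gamma(S)$.

\smallskip\noindent\emph{Step 1: projecting the value on a twist.}
We use the arc separating $S$ from $Z$ as the interval $I$ for $S$. Close up a non-separating arc $x\subset S$ by a fixed non-separating arc in $T$, and let $\tau_x$ be the twist on the resulting curve. It fixes $\pi_1(S\setminus x)$. It multiplies a loop dual to $x$ by an element which, for fixed $y_S$, is Haar distributed when $y_T$ is. Therefore $E\tau_x=E_x$ on $\A_S$. Put
\[
 e_x=(1-E_x)\,Ec(\tau_x)\in\ker E_x.
\]
For $\gamma\in\Gamma(S)$ we have $\gamma\tau_x\gamma^{-1}=\tau_{\gamma x}$, so \eqref{eq:conj} gives
\begin{equation}\label{eq:nat}
 e_{\gamma x}=\gamma e_x+(1-E_{\gamma x})c(\gamma).
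\end{equation}
For a system $\{x,y\}$, and for a triangle with sides $x,y,w$, define
\[
 \kappa_{xy}=(1-E_y)e_x-(1-E_x)e_y,\qquad \lambda_x=E_x(e_y-e_w).
\]
Define $\lambda_y$ and $\lambda_w$ by cyclic permutation. By Lemma~\ref{lem:E}(a), the terms involving $c(\gamma)$ cancel when we apply \eqref{eq:nat}. So these vectors are natural under $\Gamma(S)$, and in particular they are fixed by the stabiliser of $x$ and $y$. By Proposition~\ref{prop:inv} they are functions of $(x,y,\mu_S)$.

\smallskip\noindent\emph{Step 2: removing $\mu_S$.}
Choose a probability measure on $G^2$ which the commutator map sends to Haar measure. Let $F_1$ integrate $y_W$ against it, let $F_2$ average over simultaneous conjugation of $y_{S_0}$, and put $F=F_2F_1\colon\A_S\to\A_0$. This map commutes with $\Gamma(S_0)$, and with $E_x$ for $x\subset S_0$.

From now on we consider only arcs in $S_0$, and replace $e,\kappa,\lambda$ by their images under $F$. Then \eqref{eq:nat} holds on $\Gamma(S_0)$ with $Fc$ in place of $c$. Since $\mu_S=\mu_W\mu_{S_0}$, the vectors $\kappa$ and $\lambda$ are now conjugation invariant functions of $(x,y)$ alone.

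\smallskip\noindent\emph{Step 3: the natural vectors vanish.}
The vector $\kappa_{xy}=-\kappa_{yx}$ is killed by $E_x$ and by $E_y$. For a system $\{x,y,z\}$ we have
\begin{equation}\label{eq:three}
 (1-E_z)\kappa_{xy}+(1-E_x)\kappa_{yz}+(1-E_y)\kappa_{zx}=0.
\end{equation}
By Lemma~\ref{lem:E}(b), $E_x$ acts on invariant functions of $(x,y)$ as follows. It is the identity if $y$ is nested inside $x$. It integrates over $y$ if the arcs are linked. It averages over conjugation of $y$ if they lie side by side. In particular $\kappa_{xy}=0$ for nested pairs.

For any other pair, with $x$ starting first, choose $z$ which encloses $x$ and is linked with $y$. Then $\kappa_{zx}=0$, and
\[
 E_z\kappa_{xy}=\int\kappa_{xy}\,dy=\int E_x\kappa_{xy}\,dy=0 .
\]
So \eqref{eq:three} becomes $\kappa_{xy}=(1-E_x)\kappa_{zy}$. Integrate this over $z$, with $x$ and $y$ fixed. We have $\int\kappa_{zy}\,dz=E_y\kappa_{zy}=0$, and the substitution defining $E_x$ multiplies $z$ on either side by elements independent of $z$. Hence $\kappa_{xy}=0$.

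We may now put $e_{xy}=e_x+E_xe_y=e_y+E_ye_x$. For a triangle, $\lambda_x=e_{xy}-e_{xw}$, so $\lambda_x+\lambda_y+\lambda_w=0$. Also, $\lambda_x$ is fixed by $E_x$ and killed by $E_xE_y$, and similarly for the other two. If $x,y$ lie side by side, then $E_x=E_y=E_xE_y$ on invariant functions of $(x,y)$. So $\lambda_x=\lambda_y=0$, and then $\lambda_w=0$. If the sides are pairwise linked, each $\lambda$ is a function of the corresponding side alone, with mean zero. Applying $E_x$ to their sum gives $\lambda_x=0$, and likewise for $y$ and $w$.

\smallskip\noindent\emph{Step 4: a fixed point for $Fc$.}
As $\kappa=0$, the affine projections $u\mapsto E_xu+e_x$ of $\A_0$ commute for $x$ in a system. For a full system of $S_0$, their common fixed set is a coset of the space $\A(G\times P)$ of functions of $p'$. As $\lambda=0$, this coset is unchanged by slides. By Lemma~\ref{lem:slide} and \eqref{eq:nat}, it is invariant under the affine action defined by $Fc$. The group $\Gamma(S_0)$ acts on it by translations, and hence trivially, being perfect. So $Fc$ is a coboundary on $\Gamma(S_0)$.

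\smallskip\noindent\emph{Step 5: returning to $c$.}
By Lemma~\ref{lem:kun}, $c|_{\Gamma(S_0)}$ is cohomologous to a cocycle $c_0$ with values in $\A_0$. Applying $FE$, we see that $F_2c_0$ is a coboundary. Now carry out the construction of $\tau_x$ for the arc of $S_0$ parallel to $\partial S_0\setminus I$. The resulting twist $\beta$ commutes with $\Gamma(S_0)$, and conjugates $y_{S_0}$ by an element which is Haar distributed when $y_T$ is. By \eqref{eq:comm}, $c_0$ is cohomologous to $\beta c_0$. Applying $E$, we find that $c_0$ is cohomologous to $E\beta c_0=F_2c_0$.
\end{proof}

\begin{theorem}\label{thm:fun}
For $g\geq8$, the group $H^1(\Gamma,\A(R\times P))$ vanishes.
\end{theorem}

\begin{proof}
Suppose a cocycle is a coboundary on the first $h$ handles, where $4\leq h<g$. Consider the block of the first $h+1$ handles, and absorb the others into $P$. Let $X_1,X_2,X_3$ be its first, last and second handle. By Lemma~\ref{lem:top}, their stabilisers are conjugate, and the first two generate. Lemma~\ref{lem:patch} with $X_0=\emptyset$ shows that the cocycle is a coboundary on this block. Proposition~\ref{prop:block} starts the induction.
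\end{proof}

\subsection{Vector fields}

Let $\mathcal V$ be the module of band-limited vector fields on $R\times P$ tangent to $R$. For $v\in\mathcal V$ and $w\in\pi$, let $v(w)\in\A(R\times P)\otimes\g$ be the derivative along $v$ of the holonomy of $w$, right translated to $\g$. Then
\[
 v(xy)=v(x)+\Ad_xv(y),\qquad (\gamma v)(\gamma w)=\gamma(v(w)).
\]

\begin{theorem}\label{thm:R}
For $g\geq9$, the group $H^1(\Gamma,\mathcal V)$ vanishes. Consequently, the action of $\Gamma$ on $R$ is locally rigid.
\end{theorem}

\begin{proof}
Let $a$ be a non-separating arc. We first show that $H^1(\Gamma_a,\A(R\times P))=0$. Choose $x_1$ linked with $a$, and $e$ as in Lemma~\ref{lem:top}(d). Extend to a system $\{a,x_1,x_2,x_3\}$ with each $x_i$ linked with $a$, and with $x_2$ disjoint from $e$. Each $\Gamma_{a,x_i}$ is conjugate to the group of a block of $g-1$ handles, and the first two generate $\Gamma_a$. So Theorem~\ref{thm:fun} and Lemma~\ref{lem:patch} apply.

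Let $c\colon\Gamma\to\mathcal V$ be a cocycle. On $\Gamma_a$ we can now write $c(\gamma)(a)=\phi-\gamma\phi$. Put $\ell_a(v)=v(a)-\phi$. Translating by $\Gamma$, we obtain for each non-separating arc $x$, oriented from its first end, an affine map $\ell_x$ with linear part $v\mapsto v(x)$, such that
\[
 \ell_{\gamma x}(\gamma\cdot v)=\gamma\,\ell_x(v).
\]
For the other orientation put $\ell_{x^{-1}}=-\Ad_x^{-1}\ell_x$.

The \emph{defect} $\ell_{xy}-\ell_x-\Ad_x\ell_y$ of a triangle does not depend on $v$, and is natural. By Proposition~\ref{prop:inv} it is a function of $(x,y,\mu,p)$, and we suppress $\mu$ and $p$. By Lemma~\ref{lem:top}(a) this function depends only on the order of the corners. Its vanishing does not depend on which corner is listed first. For three successive arcs $x,y,z$, with corners $p_0,\dots,p_3$ in any order, the defects of the four triangles satisfy
\begin{equation}\label{eq:quad}
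 \omega_{012}(x,y)+\omega_{023}(xy,z)=\Ad_x\omega_{123}(y,z)+\omega_{013}(x,yz).
\end{equation}

For $p_0<p_1<p_2<p_3$ all four are the same function $\omega$. Integrating over $z$, and putting $f(x)=\int\omega(x,z)\,dz$, we get
\[
 \omega(x,y)=f(x)+\Ad_xf(y)-f(xy).
\]
Replace $\ell_x$ by $\ell_x+f(x)$ for the arcs oriented from their first end. Then every cyclically increasing triangle has defect zero.

Let $\omega'$ be the new defect for $p_0>p_1>p_2$. Three further cases of \eqref{eq:quad} are
\begin{align*}
 p_0>p_1>p_3>p_2&:& \omega'(x,y)&=\omega'(x,yz),\\
 p_0>p_2>p_1>p_3&:& \omega'(xy,z)&=\omega'(x,yz),\\
 p_1>p_0>p_2>p_3&:& \omega'(xy,z)&=\Ad_x\omega'(y,z).
\end{align*}
Thus $\omega'$ is independent of $x$ and $y$, and is $\Ad$-invariant. Since $\g$ is semisimple, $\omega'=0$.

A full system is a basis of $\pi$, so there is a unique $v\in\mathcal V$ with $\ell_x(v)=0$ for all its arcs. As all defects vanish, $v$ is unchanged by slides. By Lemma~\ref{lem:slide} it is fixed by $\Gamma$. The last assertion follows from Proposition~\ref{prop:KAM}, with $P$ trivial.
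\end{proof}

\subsection{Stable bundles}

\begin{theorem}\label{thm:M}
For $G=\SU(n)$ and $g\geq2n^2+4$, the group $H^1(\Gamma,\A(M,TM))$ vanishes. Consequently, the action of $\Gamma$ on $M$ is locally rigid.
\end{theorem}

\begin{proof}
Every point of $R_\zeta$ is irreducible, and $R_\zeta\to M$ is a principal $\mathrm{PU}(n)$-bundle. The symplectic form identifies $\A(M,TM)$ with the basic forms in $\Omega=\A(R_\zeta,T^*R_\zeta)$. Let $c$ be a cocycle. For a set $C$ of handles, let $U_C\subset R_\zeta$ be the open set where $y_C$ is irreducible. The sets $U_C$ with $1\leq|C|\leq m=n^2-1$ cover $R_\zeta$, as one sees by adding handles which lower the dimension of the commutant. We use only such $C$.

\smallskip\noindent\emph{Step 1: local solutions.}
By Lemma~\ref{lem:top}(a) there are coordinates $(y_C,y')$ with $\mu=\mu(y_C)\mu(y')$, in which $\Gamma_C$ acts in the standard way on $y'\in G^{2h}$. Here $h=g-|C|\geq9$. Through an irreducible $y_C$, choose a small slice for the conjugation action which is transverse to the fibre of $\mu$. The slice is then the product of an open subset of $G$ and a ball. This identifies the corresponding open subset of $M$, equivariantly for $\Gamma_C$, with
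\[
 \{y'\mid\mu(y')\in O\}\times\text{ball}\ \subset\ G^{2h}\times P,
\]
where $O\subset G$ is open and $P$ is a torus. The vector fields on $G^{2h}\times P$ form the direct sum of $\mathcal V$ and copies of the functions. Cutoff functions on the slice are $\Gamma_C$-invariant. So Theorems~\ref{thm:fun} and~\ref{thm:R}, with a partition of unity, give a section $\phi_C$ of $\Omega$ over $U_C$ such that $c(\gamma)=(1-\gamma)\phi_C$ there for all $\gamma\in\Gamma_C$.

\smallskip\noindent\emph{Step 2: gluing.}
By Proposition~\ref{prop:inv}, $\phi_C-\phi_{C'}$ is the pull-back of a unique form in the variables $y_{C\cup C'}$. Let $i,j\notin C$ be distinct handles. Freezing $y_j$ in the identity
\[
 \phi_C-\phi_i=(\phi_C-\phi_j)-(\phi_i-\phi_j)
\]
shows that $\phi_C-\phi_i$ is the sum of a form $f_C$ in $y_C$ and a form in $y_i$. Such a decomposition of a $1$-form is unique, and the same identity shows that $f_C$ does not depend on $i$.

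Replace each $\phi_C$ by $\phi_C-f_C$. Then $\phi_C-\phi_i$ is a form in $y_i$ alone. By symmetry $\phi_i=\phi_j$ on $U_i\cap U_j$, and hence $\phi_C=\phi_i$ on $U_C\cap U_i$. Finally, $\phi_C-\phi_{C'}$ is a form in $y_{C\cup C'}$ which vanishes on $U_i$ for $i\notin C\cup C'$. By Lemma~\ref{lem:fib} it is zero. So the $\phi_C$ glue to some $\phi\in\Omega$. The cocycle $c'(\gamma)=c(\gamma)-(1-\gamma)\phi$ vanishes on $U_C$ whenever $\gamma\in\Gamma_C$.

\smallskip\noindent\emph{Step 3: $c'$ is zero.}
Let $S_0$ be any block of two handles. Choose further such blocks $S_1,\dots,S_m$, all disjoint, and let $\gamma_j\in\Gamma(S_j)$. Let $O_j$ be the open set where the handles outside $S_j$ form an irreducible tuple. It is invariant under all the $\gamma_i$, and $c'(\gamma_j)$ vanishes on it. The sets $O_0,\dots,O_m$ cover $R_\zeta$, because each $C$ misses one of the blocks. Put
\[
 w_l=(\gamma_1-1)\cdots(\gamma_l-1)\,c'(\gamma_0).
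\]
By \eqref{eq:comm}, $w_m$ is symmetric in $\gamma_0,\dots,\gamma_m$. So it vanishes on every $O_j$, and is zero.

Suppose $w_l=0$ for all choices of the $\gamma_j$. Then $w_{l-1}$ is invariant under $\Gamma(S_l)$, so it is a form in the handles outside $S_l$. It vanishes on $O_0$, and hence wherever a handle of $S_l$ is irreducible. By Lemma~\ref{lem:fib} it is zero. By induction $c'(\gamma_0)=w_0=0$, and Lemma~\ref{lem:top}(c) gives $c'=0$.

\smallskip\noindent\emph{Step 4: descent to $M$.}
The values of $c$ are basic, so we may average $\phi$ over $G$. Its contraction with the vector field generated by $\xi\in\g$ is then a $\Gamma$-invariant function. By Proposition~\ref{prop:inv} this function depends only on $y_1$, and also only on $y_2$, so it is constant. As a function of $\xi$ it is linear and $\Ad$-invariant, hence zero. Thus $\phi$ is basic, and $c$ is a coboundary in $\A(M,TM)$. Proposition~\ref{prop:KAM} completes the proof.
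\end{proof}

\end{document}
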